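\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
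\DeclareMathOperator{\Exp}{Exp}

\title{A Caffarelli Theorem on the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the analogue of Caffarelli's contraction theorem on the round sphere, up to a universal constant. Every smooth positive probability density on $\Sn$ with Bakry--\'Emery curvature at least $\kappa>0$ is the image of the uniform measure under a diffeomorphism with Lipschitz constant $C\sqrt{n/\kappa}$. It is therefore also a $C/\sqrt\kappa$-Lipschitz image of the Gaussian measure. The dependence on $\kappa/n$ is optimal. In high dimension, the map solves Alexandrov's integral curvature problem after a projective change of variables.

The optimal map for the squared distance does not have this property: its Lipschitz constant can be exponential in $n$ while $\kappa/n$ stays bounded below. We also obtain explicit Gaussian transport bounds for measures on convex subsets of spherical caps, and for semiconvex weights on symmetric spaces of compact type.
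\end{abstract}

\section{Introduction}

Throughout, $n\ge2$ and $(\Sn,g)$ is the unit sphere of $\R^{n+1}$, with distance $d$ and uniform probability measure $\sigma$. The standard Gaussian measure on $\R^n$ is $\gamma_n$. Riemannian Hessians are denoted by $\nabla^2$ and Euclidean ones by $D^2$. A probability measure $\nu\propto e^{-W}\mathrm{vol}$ on a Riemannian manifold satisfies $\CD(\kappa,\infty)$ if
\begin{equation}\label{eq:CD}
\Ric+\nabla^2W\succeq\kappa g .
\end{equation}
We call $\nu$ a \emph{$\Lambda$-Lipschitz image} of $\mu$ if $\nu=T_\#\mu$ for a map with $\Lip(T)\le\Lambda$.

Caffarelli's theorem \cite{Caf00} states that a $\CD(\kappa,\infty)$ measure on $\R^n$, or on a convex subset, is a $\kappa^{-1/2}$-Lipschitz image of $\gamma_n$ when $\kappa>0$, and that the Brenier map achieves this bound. Riemannian versions were proposed by E.~Milman \cite{Mil} and, for the half-sphere, by Beck and Jerison \cite{BJ}. On general manifolds the statement fails with every constant \cite{DM}. This leaves the question for the basic curved model, the round sphere.

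\subsection{Spherical problem}

On $\Sn$, condition \eqref{eq:CD} reads $\nabla^2W\succeq-(n-1-\kappa)g$. The problem is whether this condition alone makes $\nu$ a Lipschitz image of $\sigma$, with a constant that depends only on the ratio $\kappa/n$. It is not a perturbative question. For a fixed ratio, the oscillation and the gradient of $W$ can be of order $n$, the two measures can be almost mutually singular, and $\nabla^2W$ has no upper bound. The answer is positive.

\begin{theorem}[Spherical Caffarelli theorem]\label{thm:main}
There is a universal constant $C$ with the following property. Let $W\in C^\infty(\Sn)$, and assume that $\nu\propto e^{-W}\sigma$ satisfies $\CD(\kappa,\infty)$ with $\kappa>-2$. Then there is a smooth diffeomorphism $T$ of $\Sn$ such that
\[
T_\#\sigma=\nu,\qquad \Lip(T)\le C\sqrt{\frac{n+1}{\kappa+2}} .
\]
Moreover, $\nu$ is a $3C(\kappa+2)^{-1/2}$-Lipschitz image of $\gamma_n$.
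\end{theorem}

The square root cannot be improved (Remark~\ref{rem:sharp}). The obvious candidate for $T$ is McCann's optimal map for the cost $d^2/2$ \cite{McC}. Our second result shows that it fails by an exponential factor.

\begin{theorem}[Failure for the quadratic cost]\label{thm:mccann}
Let $w(x)=-\frac12x_1^2+\frac18x_2^2(1+x_1^2)$. For $0<\eps<1$, the measure
\[
\nu_n\propto e^{-(1-\eps)(n-1)w}\sigma
\]
on $\Sn$ satisfies $\CD(\eps(n-1),\infty)$. There is $\eps_0>0$ such that, for $0<\eps\le\eps_0$, the McCann maps $T_n$ from $\sigma$ to $\nu_n$ satisfy
\[
\liminf_{n\to\infty}\frac1n\log\Lip(T_n)>0 .
\]
\end{theorem}

\subsection{Cone-measure theorem and further results}

Theorem~\ref{thm:main} is a case of Theorem~\ref{thm:cone}, which concerns the direction of a random point in a uniformly convex body. We take the map that sends a unit normal of an auxiliary convex body to the direction of the corresponding boundary point. A maximum principle bounds its derivative in terms of the ratio between the outer and inner radii of that body. The equation for the body need not be solvable for the given target, so we first apply a projective transformation of bounded distortion. Volume inequalities then bound the ratio independently of the dimension.

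Two further theorems have explicit constants. The first allows the weight to have convex support. A $\CD(\kappa,\infty)$ measure on a convex subset of a cap of radius $r<\pi/2$ is a Lipschitz image of $\gamma_n$ with constant
\[
\bigl((\kappa+2)\cos^2r-2\bigr)^{-1/2},
\]
provided that the bracket is positive (Theorem~\ref{thm:cap}). Larger convex supports are not covered here. The second shows that the normalised volume of any symmetric space of compact type with $\Ric\succeq\rho g$ is a $\sqrt{3/\rho}$-Lipschitz image of the Gaussian measure of the same dimension. It also allows weights whose Hessian is bounded below by a fixed fraction of $-\rho g$ (Theorem~\ref{thm:sym}).

Sections~\ref{sec:main} and~\ref{sec:proof} contain the cone-measure theorem and its proof. Section~\ref{sec:mccann} proves Theorem~\ref{thm:mccann}. Sections~\ref{sec:cap} and~\ref{sec:sym} treat caps and symmetric spaces, and do not depend on the earlier results.

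\section{Related works}

Milman \cite{Mil} conjectured contraction theorems for positively curved spaces and showed that they imply comparisons for all eigenvalues. Aryan \cite{Ary} found spectral obstructions to these conjectures. Dudarov and Mikulincer \cite{DM} constructed a weighted surface satisfying $\CD(1/2,\infty)$ that is not a Lipschitz image of $\gamma_2$. For positive results on unweighted volume measures, see Ge and Serres \cite{GS} and Aryan, Han and Zhu \cite{AHZ}.

For weights on the round sphere, the closest result is due to Fathi, Mikulincer and Shenfeld \cite[Theorem 2]{FMS}. If $W$ is $L$-Lipschitz, their heat-flow map from $\sigma$ to $\nu$ has Lipschitz constant at most
\[
\exp\Bigl(35\Bigl(\frac{L}{\sqrt{n-1}}+\frac{L^2}{n-1}\Bigr)\Bigr).
\]
Condition \eqref{eq:CD} only gives $L=O(n)$, so this bound is $e^{O(n)}$ in the setting of Theorem~\ref{thm:main}. We know of no earlier dimension-free bound under \eqref{eq:CD}.

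Loeper \cite{Loe} proved that McCann maps between smooth positive densities on $\Sn$ are smooth. Fathi, Fradelizi, Gozlan and Zugmeyer \cite{FFGZ} answered the question of Beck and Jerison negatively. They showed that injective transports from the half-sphere to log-concave targets admit no uniform Lipschitz bound. Their obstruction comes from the boundary and applies to all homeomorphisms. The one in Theorem~\ref{thm:mccann} is specific to the quadratic cost.

Oliker \cite{Oli} and Bertrand \cite{Ber} interpreted Alexandrov's problem as optimal transport for the cost $-\log\ip xy$. Our maximum principles follow Caffarelli's method. Versions of that method for densities that are negative powers of convex functions are due to Carlier, Figalli and Santambrogio \cite{CFS} and to Ammari and Figalli \cite{AF}. Proposition~\ref{prop:hess} is a homogeneous variant of this computation. In Section~\ref{sec:cap} we use Gw\'o\'zd\'z's estimate for Lipschitz perturbations \cite{Gwo} as a qualitative bound. As in that paper, we penalise by the Brenier potential to obtain a maximum point.

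\section{Main cone-measure estimate}\label{sec:main}

Put $N=n+1$. Let $B$ be the unit ball of $\R^N$, and write $|K|$ for volume. The one-homogeneous extension $F$ of a smooth function $f>0$ on $\Sn$ satisfies $D^2F(y)y=0$. For $|y|=1$, the restriction of $D^2F(y)$ to $y^\perp$ is $\nabla^2f+fg$.

\begin{definition}[Uniformly convex gauge]
Let $0<\eps\le1$. We call $F$ an \emph{$\eps$-convex gauge} if $\nabla^2f+fg\succeq\eps fg$. Equivalently,
\begin{equation}\label{eq:gauge}
D^2F(y)(\xi,\xi)\ge\eps\,\frac{F(y)}{|y|^2}\dist(\xi,\R y)^2\qquad(y\ne0,\ \xi\in\R^N).
\end{equation}
We set $K_F=\{F\le1\}$, and let $\nu_F$ be the law of $Y/|Y|$ for $Y$ uniform in $K_F$. Thus $\nu_F\propto f^{-N}\sigma$.
\end{definition}

\begin{theorem}[Transport onto cone measures]\label{thm:cone}
For every $R\ge1$ there is $C(R)$, independent of $n$, with the following property. If $F$ is an $\eps$-convex gauge with $|y|\le F(y)\le R|y|$, then some smooth diffeomorphism $T$ of $\Sn$ satisfies $T_\#\sigma=\nu_F$ and $\Lip(T)\le C(R)\eps^{-1/2}$.
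\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Evaluating \eqref{eq:CD} at a maximum of $W$ gives $\kappa\le n-1$. Hence $\eps=(\kappa+2)/N$ lies in $(0,1]$. For $f=e^{(W-\min W)/N}$ we have $\nu=\nu_F$ and
\[
f^{-1}\nabla^2f\succeq\nabla^2\log f\succeq(\eps-1)g .
\]
So $F$ is $\eps$-convex. Integrating $\nabla^2\log f\succeq-g$ along geodesics from a maximum point gives $1\le f\le e^{\pi^2/2}$. Theorem~\ref{thm:cone} therefore applies with a universal $R$. For the last assertion, compose with the $\sqrt{3/(n-1)}$-Lipschitz map from $\gamma_n$ to $\sigma$ given by Theorem~\ref{thm:sym}.
\end{proof}

\begin{corollary}[Spectrum and waists]
Let $\nu$ be as in Theorem~\ref{thm:main}. There is a universal $c>0$ such that:
\begin{enumerate}
\item[(i)] The eigenvalues of the weighted Laplacians satisfy $\lambda_k(\nu)\ge c\,\frac{\kappa+2}{n+1}\lambda_k(\sigma)$ for all $k$.
\item[(ii)] For $k\le n$, every continuous $\phi:\Sn\to\R^k$ has a fibre whose $t$-neighbourhood has $\nu$-measure at least $\gamma_k\{|z|\le ct\sqrt{\kappa+2}\}$ for all $t>0$.
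\end{enumerate}
\end{corollary}

\begin{proof}
A $\Lambda$-Lipschitz transport from $\mu$ to $\nu$ gives $\lambda_k(\nu)\ge\Lambda^{-2}\lambda_k(\mu)$ \cite[Theorem 1.7]{Mil}, which proves (i). By Gromov's theorem \cite{Gro}, every continuous map $\R^n\to\R^k$ has a fibre whose $t$-neighbourhoods have $\gamma_n$-measure at least $\gamma_k\{|z|\le t\}$. Apply this to the composition of $\phi$ with the Gaussian transport.
\end{proof}

\begin{remark}[Sharpness]\label{rem:sharp}
Fix $0<\eps<1$ and take $W=-\frac12(1-\eps)(n-1)x_1^2$. Then \eqref{eq:CD} holds with $\kappa=\eps(n-1)$. The density of $x_1$ under $\nu$ is proportional to $(1-s^2)^{(n-2)/2}e^{(1-\eps)(n-1)s^2/2}$, so $n\operatorname{Var}_\nu(x_1)\to1/\eps$. If $\nu$ is a $\Lambda_n$-Lipschitz image of $\sigma$, the Poincar\'e inequality for $\sigma$ gives $n\operatorname{Var}_\nu(x_1)\le\Lambda_n^2$. Hence $\liminf\Lambda_n\ge\eps^{-1/2}$.
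\end{remark}

\subsection{Alexandrov's problem in homogeneous form}

Call $h\in C^\infty(\Sn)$ \emph{admissible} if $h>0$ and $\nabla^2h+hg\succ0$. Its one-homogeneous extension $H$ is the support function of a smooth convex body $L$ with the origin in its interior. The map $\nabla H:\Sn\to\partial L$ is the inverse of the Gauss map, so
\[
S_h=\nabla H/|\nabla H|
\]
is a diffeomorphism of $\Sn$. We write
\[
\Phi=\tfrac12H^2,\qquad a=\min h,\qquad b=\max h,\qquad Q=b/a .
\]
The matrix $D^2\Phi=HD^2H+\nabla H\otimes\nabla H$ is positive definite and zero-homogeneous. Since $L\subset bB$, on $\Sn$ we have
\begin{equation}\label{eq:basic}
a\le h\le|\nabla H|\le b,\qquad a^2\le|\nabla\Phi|\le b^2 .
\end{equation}
The map $\nabla\Phi$ is one-homogeneous and induces $S_h$ on directions. Thus $\det D^2\Phi=|\nabla\Phi|^N\operatorname{Jac}S_h$ on $\Sn$. The relation $(S_h)_\#\sigma=\nu_F$ means that $\operatorname{Jac}S_h$ is proportional to $F(S_h)^N$. It is therefore equivalent to
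\begin{equation}\label{eq:MA}
|x|\,\bigl(\det D^2\Phi(x)\bigr)^{1/N}=c\,F(\nabla\Phi(x))\qquad(x\ne0)
\end{equation}
for some $c>0$. In terms of $u=\log h$, this is
\begin{equation}\label{eq:MAu}
\log\det(\nabla^2u+du\otimes du+g)=N\log F(x+\nabla u)+N\log c\qquad\text{on }\Sn .
\end{equation}

\section{Proof of the cone-measure estimate}\label{sec:proof}

\subsection{Hessian estimate}

\begin{proposition}[Homogeneous maximum principle]\label{prop:hess}
Let $F$ be an $\eps$-convex gauge, and put $\ell=\sup_{y\ne0}|y||\nabla F(y)|/F(y)\ge1$. Every admissible solution of \eqref{eq:MA} satisfies
\[
D^2\Phi\preceq b^2Q\sqrt{15\ell/\eps}\;\Id,\qquad \Lip(S_h)\le Q^3\sqrt{15\ell/\eps}.
\]
\end{proposition}

\begin{proof}
By homogeneity, $\Phi_{\xi\xi}(x)$ attains its maximum $\lambda$ over $x\ne0$ and $|\xi|=1$ at a pair with $|x|=1$. Put $A=D^2\Phi$, $J=(\det A)^{1/N}$, $y=\nabla\Phi(x)$ and $s=\ip x\xi$. At this pair,
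\[
A\xi=\lambda\xi,\qquad\nabla\Phi_{\xi\xi}=0,\qquad A_{\xi\xi}=D^2\Phi_{\xi\xi}\preceq0 .
\]
Concavity of $\det^{1/N}$ gives $J_{\xi\xi}\le\frac JN\tr(A^{-1}A_{\xi\xi})\le0$. Euler's identity $Ax=y$ gives
\begin{equation}\label{eq:euler}
\lambda s=\ip\xi y .
\end{equation}
Differentiate \eqref{eq:MA} once and twice in the direction $\xi$, and divide by $J=cF(y)$:
\[
s+\frac{J_\xi}J=\lambda\frac{F_\xi(y)}{F(y)},\qquad
1-s^2+2s\frac{J_\xi}J+\frac{J_{\xi\xi}}J=\lambda^2\frac{F_{\xi\xi}(y)}{F(y)} .
\]
Eliminating $J_\xi$ and using \eqref{eq:euler}, we get
\begin{equation}\label{eq:atmax}
\lambda^2\frac{F_{\xi\xi}(y)}{F(y)}\le1-3s^2+2\ip\xi y\frac{F_\xi(y)}{F(y)}\le3\ell .
\end{equation}

To apply \eqref{eq:gauge}, we must check that $\xi$ is not almost parallel to $y$. Put $\hat y=y/|y|$ and $\Lambda=\lambda/|y|$, and write $\xi=\tau\hat y+\zeta$ with $\zeta\perp y$. Then $s=\tau/\Lambda$ by \eqref{eq:euler}, and $\ip x{\hat y}=h/|\nabla H|\ge1/Q$ by \eqref{eq:basic}. If $\Lambda\ge2Q$, then
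\[
|\zeta|\ge|\ip x\zeta|=|\tau|\,\bigl|\Lambda^{-1}-\ip x{\hat y}\bigr|\ge\frac{|\tau|}{2Q}.
\]
In that case $1=\tau^2+|\zeta|^2\le5Q^2|\zeta|^2$, and \eqref{eq:gauge} and \eqref{eq:atmax} give $\Lambda\le Q\sqrt{15\ell/\eps}$. This bound also holds if $\Lambda<2Q$. Finally, \eqref{eq:basic} gives $\lambda\le\Lambda b^2$ and $\|dS_h\|\le\lambda/|\nabla\Phi|\le\lambda/a^2$ on $\Sn$.
\end{proof}

\subsection{Oscillation estimate}

We use three classical inequalities; see \cite{Sch} for the first two.
\begin{itemize}
\item Blaschke--Santal\'o: $|K||K^\circ|\le|B|^2$ if the convex body $K$ has barycentre $0$.
\item Urysohn: $(|L|/|B|)^{1/N}\le\int h\,d\sigma$.
\item Poincar\'e: $\operatorname{Var}_\sigma(h)\le\frac1n\int|\nabla h|^2d\sigma$.
\end{itemize}
In the next statement, the barycentre of $K_F$ has been brought close to the origin by compressing a single direction. The proof works because such a compression changes volumes by a factor that is not exponential in $N$.

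\begin{proposition}[Dimension-free ratio of radii]\label{prop:osc}
Let $R\ge1$, $\beta=1/(32R^2)$ and $n\ge2^{15}R^4$. Let $M$ be a symmetric matrix with one eigenvalue in $[\beta/2,1]$ and all others equal to $1$. Assume that $K=K_F$ is convex, that $R^{-1}MB\subset K\subset MB$, and that its barycentre $z$ satisfies $|z|\le\beta$. Then every admissible solution of \eqref{eq:MA} has $Q\le2^{17}R^6$.
\end{proposition}

\begin{proof}
Let $Y$ be uniform in $K\subset B$, and let $\varrho(y)$ be the radial function of $L$ in the direction $y/|y|$. By the definition of the support function,
\begin{equation}\label{eq:supp}
\varrho(y)\ip xy\le h(x)\qquad(x\in\Sn,\ 0<|y|\le1).
\end{equation}
Since $\varrho(S_h(x))=|\nabla H(x)|\ge h(x)$ and $(S_h)_\#\sigma=\nu_F$,
\begin{equation}\label{eq:dom}
\mathbb P\{\varrho(Y)\le t\}\le\sigma\{h\le t\}\qquad(t>0).
\end{equation}
We also note that $|K|\ge\frac\beta2R^{-N}|B|$ and $2^N\beta>4$.

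\emph{Step 1: $h$ is small on a set of measure at least $(4R)^{-N}$.}
Let $h(x_*)=a$. The set $\{p\in B:\ip p{Mx_*}\ge|Mx_*|/2\}$ contains a ball of radius $1/4$. Its image under $R^{-1}M$ lies in $K$ and has volume at least $(4R)^{-N}|K|$. On this image, $\ip{x_*}y\ge\beta/(4R)$. By \eqref{eq:supp} and \eqref{eq:dom},
\[
\sigma(E)\ge(4R)^{-N},\qquad\text{where }E=\{h\le t_0\},\quad t_0=4Ra/\beta .
\]

\emph{Step 2: $h$ is small on a set of measure at least $\beta$.}
Consider the convex set
\[
K'=\{y\in K:\ip xy\le\beta\text{ for all }x\in E\},
\]
and suppose that $|K'|>(1-\beta)|K|$. Since $K\subset B$, its barycentre $z'$ satisfies $|z'-z|\le2\beta$, so $|z'|\le3\beta$. Thus $\ip x{y-z'}\le4\beta$ for $x\in E$ and $y\in K'$. The polar of $K'-z'$ therefore contains $\{rx:x\in E,\ 0\le r\le1/(4\beta)\}$, and
\[
\frac{|K'|\,|(K'-z')^\circ|}{|B|^2}\ge\frac\beta4R^{-N}(4\beta)^{-N}(4R)^{-N}=\frac\beta4\,2^N>1 .
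\]
This contradicts the Blaschke--Santal\'o inequality. Hence $\mathbb P\{Y\notin K'\}\ge\beta$. On $K\setminus K'$ we have $\varrho\le t_0/\beta$ by \eqref{eq:supp}. So \eqref{eq:dom} gives $\sigma\{h\le t_0/\beta\}\ge\beta$.

\emph{Step 3: upper bound for the mean.}
We have $|\nabla h|\le b$. Step 2 and the inequalities of Poincar\'e and Chebyshev yield
\begin{equation}\label{eq:mean}
\int h\,d\sigma\le\frac{t_0}\beta+\frac b{\sqrt{n\beta}}\le\frac{4Ra}{\beta^2}+\frac b{32R}.
\end{equation}

\emph{Step 4: lower bound for the mean.}
Let $h(x^*)=b$. Then $bx^*=\nabla H(x^*)\in L$, so $h(x)\ge b\ip x{x^*}$. The sector of $B$ over the cap $\{\ip x{x^*}>1/2\}$ contains an open ball of radius $1/4$. Hence $\sigma\{h>b/2\}\ge4^{-N}$, and \eqref{eq:dom} gives $\mathbb P\{\varrho(Y)>b/2\}\ge4^{-N}$. On this event $Y\in(2/b)L$. Therefore
\[
(2/b)^N|L|\ge4^{-N}|K|\ge(8R)^{-N}|B| .
\]
Urysohn's inequality gives $\int h\,d\sigma\ge b/(16R)$. With \eqref{eq:mean}, we obtain $b\le128R^2\beta^{-2}a=2^{17}R^6a$.
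\end{proof}

\subsection{Existence and projective normalisation}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Convexity and $0\le F\le R|y|$ imply $|\nabla F|\le R$.

Suppose first that $n<2^{15}R^4$. We use Moser's construction \cite{Mos}. The density $p=d\nu_F/d\sigma$, its reciprocal and its Lipschitz constant are bounded in terms of $R$. By Schauder's estimate, so is the $C^2$ norm of the mean-zero solution of $\Delta\phi=1-p$. The smooth vector fields $\nabla\phi/(1-t+tp)$, $0\le t\le1$, then have Lipschitz constants bounded in terms of $R$. Their flow at time one sends $\sigma$ to $\nu_F$, which proves the theorem in this range.

Now let $n\ge2^{15}R^4$ and $\beta=1/(32R^2)$. For $s\in[0,1]$, the gauge $G_s=(1-s)|y|+sF$ is $\eps$-convex and lies between $|y|$ and $R|y|$. Let $z_s\in B$ be the barycentre of $K_{G_s}$, and put
\[
M_s=(\Id+\beta^{-2}z_s\otimes z_s)^{-1/2},\qquad F_s=G_s\circ M_s^{-1}.
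\]
These objects depend smoothly on $s$. The eigenvalue of $M_s$ along $z_s$ lies in $[\beta/2,1]$, and $|M_sz_s|\le\beta$. So $K_{F_s}=M_sK_{G_s}$ satisfies the hypotheses of Proposition~\ref{prop:osc}. Since $|\xi|\le|M_s^{-1}\xi|\le(2/\beta)|\xi|$, formula \eqref{eq:gauge} shows that $F_s$ is $(\eps\beta^2/4)$-convex. Its constant $\ell$ is at most $2R/\beta$.

Let $I$ be the set of $s$ for which \eqref{eq:MAu}, with $F_s$ in place of $F$, has an admissible solution $(u,c)$. It contains $0$, with $u=0$ and $c=1$.

The linearisation of \eqref{eq:MAu} in $u$ is elliptic, has no term of order zero, and has index zero. By the maximum principle, its kernel consists of the constants and its range contains no nonzero constant. The linearisation in $(u,\log c)$, with $u$ of mean zero, is therefore an isomorphism between the usual H\"older spaces. By the implicit function theorem and elliptic regularity, $I$ is open.

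To see that $I$ is closed, normalise $\min h=1$. Propositions~\ref{prop:osc} and~\ref{prop:hess} bound $u$ in $C^2$, uniformly in $s\in I$. Evaluating \eqref{eq:MAu} at a maximum and a minimum of $u$ bounds $\log c$. The determinant is thus bounded below, so the equation is uniformly elliptic and concave in $\nabla^2u$, with Lipschitz lower-order terms. The Evans--Krylov and Schauder estimates \cite{CC} bound all derivatives of $u$. These last bounds may depend on $n$ and $F$, since they are used only for compactness. Hence $I=[0,1]$.

Let $h$ be the solution at $s=1$, and put $\Pi(y)=M_1^{-1}y/|M_1^{-1}y|$. This diffeomorphism of $\Sn$ is $(2/\beta)$-Lipschitz and sends $\nu_{F_1}$ to $\nu_F$. So $T=\Pi\circ S_h$ sends $\sigma$ to $\nu_F$, and
\[
\Lip(T)\le\frac2\beta\,(2^{17}R^6)^3\sqrt{\frac{120R}{\beta^3\eps}}\le CR^{24}\eps^{-1/2}.\qedhere
\]
\end{proof}

\begin{remark}[Even weights]
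If $W$ is even and $n$ is large, then $M_1=\Id$ and $T=S_h$. We have $\varrho(y)\ip xy\le h(x)$ on $\Sn\times\Sn$, with equality when $y=S_h(x)$. Hence $T$ is optimal for the cost $-\log\ip xy$, taken to be $+\infty$ when $\ip xy\le0$. The measures of Theorem~\ref{thm:mccann} are even. For them, the optimal map has bounded Lipschitz constant for the cost $-\log\cos d$ and exponentially large constant for the cost $d^2/2$.
\end{remark}

\section{The quadratic cost}\label{sec:mccann}

We first check the curvature assertion of Theorem~\ref{thm:mccann}. For a unit tangent vector $\xi$ at $x$, the identity $\nabla^2w(\xi,\xi)=D^2w(\xi,\xi)-\ip x{Dw}$ gives
\begin{align*}
1+\nabla^2w(\xi,\xi)
&=(1-\tfrac14x_2^2)(1-\xi_1^2)+\tfrac14(1+x_1^2)\xi_2^2+x_1^2(1-\tfrac12x_2^2)+x_1x_2\xi_1\xi_2\\
&\ge\xi_2^2+\tfrac12x_1^2-|x_1\xi_2|\ge0 .
\end{align*}
So $\nu_n$ satisfies $\CD(\eps(n-1),\infty)$.

For the lower bound, we reduce to two variables and let $n\to\infty$. A subexponential Lipschitz bound will force the limiting potential to have different increments along two paths with the same endpoints.

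\subsection{The limiting plan}

Write $c=d^2/2$. Let $\mathbb H=\{x\in\Sn:x_3\ge0,\ x_4=\dots=x_{n+1}=0\}$, a two-dimensional hemisphere with centre $o$. We use the coordinates
\[
p(\theta,t)=(\sin\theta,\ \cos\theta\sin t,\ \cos\theta\cos t),\qquad o=p(0,0).
\]
On $\mathbb H$, put $v=-\log x_3=-\log\cos d(o,\cdot)$ and $V_\eps=v+(1-\eps)w$, where now $0\le\eps\le1$. Explicitly,
\begin{equation}\label{eq:V}
V_\eps(\theta,t)=-\log\cos t-\log\cos\theta+(1-\eps)\Bigl[-\tfrac12\sin^2\theta+\tfrac18\sin^2t\,(1-\sin^4\theta)\Bigr].
\end{equation}
In particular, $V_\eps\ge-\log\cos t$. We define
\[
r_\eps=\arccos e^{-V_\eps},\qquad\text{so that }r_\eps(\theta,t)\ge|t| .
\]

\begin{lemma}[Limit of subexponential maps]\label{lem:limit}
Fix $\eps\in(0,1)$, and assume that $\log\Lip(T_n)=o(n)$ along a subsequence. Then there is a compact $c$-cyclically monotone set $\Gamma\subset\mathbb H\times\mathbb H$, invariant under reflecting $\theta$ in both factors, such that:
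\begin{enumerate}
\item[(i)] For each interior point $y$ of $\mathbb H$, there is $x$ with $(x,y)\in\Gamma$ and $d(o,x)\le r_\eps(y)$.
\item[(ii)] For each $t\in[0,\pi/2)$, there is $s\in[r_\eps(0,t),\pi/2]$ with $(p(0,s),p(0,t))\in\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The graph of the continuous map $T_n$ is the support of the optimal plan, so it is cyclically monotone. By uniqueness \cite{McC}, $T_n$ commutes with coordinate reflections and with $O(n-1)$ acting on $(x_3,\dots,x_{n+1})$. Thus $x_i=0$ implies $(T_nx)_i=0$. Monotonicity applied to $x$ and its reflection gives $x_i(T_nx)_i\ge0$. It follows that $T_n$ preserves $\mathbb H$. It also maps the arc $\{p(0,t):0\le t\le\pi/2\}$ into itself and fixes its endpoints, so it maps this arc onto itself.

Each $O(n-1)$-orbit meets $\mathbb H$ exactly once. Hence $T_n|_{\mathbb H}$ transports the two quotient measures. Their densities with respect to area are proportional to $x_3^{n-2}$ and $x_3^{n-2}e^{-(1-\eps)(n-1)w}$. The functions $v,V_\eps:\mathbb H\to[0,\infty]$ are continuous and vanish at $o$. So the normalised densities are
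\[
e^{-(n-2)v+o(n)}\qquad\text{and}\qquad e^{-(n-2)V_\eps+o(n)},
\]
with uniform error terms. Let $\Gamma$ be a Hausdorff limit of the graphs of $T_n|_{\mathbb H}$ along a further subsequence. It inherits cyclical monotonicity and the symmetry.

For (i), fix $\delta>0$. The disc of radius $\delta$ about $y$ has target mass at least $e^{-nV_\eps(y)-o(n)}$. The set $\{v\ge V_\eps(y)+\delta\}$ has exponentially smaller source mass. For large $n$, some point with $v<V_\eps(y)+\delta$ is therefore mapped into that disc. Let $n\to\infty$ and then $\delta\to0$.

For (ii), it suffices by surjectivity on the arc to show that $V_\eps(y)\le v(x)$ on $\Gamma$. Let $(x^n,T_nx^n)\to(x,y)$ with $v(x)<\infty$. Note that $\Lip(T_n)\ge1$, since $T_n$ is onto. For large $n$, the disc of radius $\delta/\Lip(T_n)$ about $x^n$ lies within $2\delta$ of $x$, and its image lies within $2\delta$ of $y$. Its area is $e^{-o(n)}$. Comparing masses gives
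\[
\inf_{d(y,\cdot)\le2\delta}V_\eps\le\sup_{d(x,\cdot)\le2\delta}v .
\]
Let $\delta\to0$.
\end{proof}

\subsection{Comparison of two paths}

\begin{lemma}[Momentum along a parallel]\label{lem:mom}
There is $\delta_0>0$ such that, for $0\le t\le r\le\delta_0$, $0\le\eta\le\delta_0$ and $x\in\mathbb H$ with $d(o,x)\le r$,
\[
-\partial_t\,c(x,p(\eta,t))\le e^{-\eta^2/10}(r-t).
\]
\end{lemma}

\begin{proof}
Write $x=p(\alpha,s)$, so that $|s|\le r$. Put $D=d(x,p(\eta,t))$ and $u=\cos\alpha\sin(s-t)$. From $\cos D=\sin\alpha\sin\eta+\cos\alpha\cos\eta\cos(s-t)$ we get
\[
-\partial_tc=\frac D{\sin D}\,u\cos\eta .
\]
We may assume that $u>0$. We have
\[
\sin^2D-u^2=\bigl(\sin\alpha\cos\eta-\cos\alpha\sin\eta\cos(s-t)\bigr)^2\in[0,\,2\alpha^2+2\eta^2].
\]
The function $z\mapsto\log(\arcsin\sqrt z/\sqrt z)$ has derivative $1/6<1/5$ at $0$. For small $\delta_0$, it follows that
\[
\frac D{\sin D}\le\frac{\arcsin u}u\,e^{2(\alpha^2+\eta^2)/5}.
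\]
Convexity of $\arcsin$ on $[0,1]$ gives $\arcsin u\le(s-t)\cos\alpha$. We conclude using $\cos\alpha\cos\eta\le e^{-(\alpha^2+\eta^2)/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mccann}]
Choose $t_*\in(0,\delta_0]$ such that $r_\eps\le\delta_0$ on $[0,t_*]^2$ for all $\eps\in[0,1]$. For $0\le\eta\le t_*$, set
\[
I_\eps(\eta)=\int_0^{t_*}\bigl(r_\eps(\eta,t)-t\bigr)\,dt .
\]
Suppose that the conclusion fails for some $\eps$, and take $\Gamma$ from Lemma~\ref{lem:limit}. By cyclical monotonicity \cite[Chapter 5]{Vil}, there is a Lipschitz function $\psi$ on $\mathbb H$ such that $y$ minimises $\psi+c(x,\cdot)$ whenever $(x,y)\in\Gamma$. Averaging $\psi$ with its reflection, we may take it even in $\theta$. Along any smooth curve in the interior of $\mathbb H$, the derivative of $\psi$ exists at almost every point $y$. There it equals the derivative of $-c(x,\cdot)$, for every $x$ with $(x,y)\in\Gamma$.

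Along $\theta=0$, Lemma~\ref{lem:limit}(ii) gives $\psi(0,t_*)-\psi(0,0)\ge I_\eps(0)$. The curve $\theta\mapsto p(\theta,t_*)$ is a unit-speed geodesic, and $\nabla^2c(x,\cdot)\preceq g$. The minimising property at $p(0,t_*)$ and evenness therefore give $\psi(\eta,t_*)\ge\psi(0,t_*)-\eta^2/2$. Hence
\begin{equation}\label{eq:path1}
\psi(\eta,t_*)-\psi(0,0)\ge I_\eps(0)-\eta^2/2 .
\end{equation}

Now go from $o$ to $p(\eta,0)$ along $t=0$, and then to $p(\eta,t_*)$ along $\theta=\eta$. At each point choose $x$ by Lemma~\ref{lem:limit}(i). On the first piece, smoothness of $c$ gives $-\partial_\theta c(x,p(\theta,0))\le-\theta+Cd(o,x)$ with a universal $C$. On the second piece, Lemma~\ref{lem:mom} applies. Integrating and comparing with \eqref{eq:path1}, we obtain
\begin{equation}\label{eq:nec}
I_\eps(0)\le e^{-\eta^2/10}I_\eps(\eta)+C\int_0^\eta r_\eps(\theta,0)\,d\theta\qquad(0\le\eta\le t_*).
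\end{equation}

Both sides of \eqref{eq:nec} are explicit and continuous in $\eps\in[0,1]$. It remains to find one $\eta$ for which the inequality is false at $\eps=0$. By \eqref{eq:V}, $V_0(\theta,t)\le V_0(0,t)+C\theta^4$. The function $V\mapsto(\arccos e^{-V})^2$ is increasing and Lipschitz near $0$, so
\[
r_0(\theta,t)^2\le r_0(0,t)^2+C\theta^4 .
\]
Thus $r_0(\theta,0)\le C\theta^2$. Since $r_0(0,t)\ge t$, we also have
\[
r_0(\eta,t)-r_0(0,t)\le C\min\{\eta^2,\eta^4/t\}\le C\eta^3t^{-1/2}.
\]
At $\eps=0$, the right side of \eqref{eq:nec} is therefore at most $e^{-\eta^2/10}I_0(0)+C\eta^3$. By \eqref{eq:V}, $I_0(0)>0$. So \eqref{eq:nec} is false for some small $\eta$ at $\eps=0$, and hence for all sufficiently small $\eps$.
\end{proof}

\section{Convex subsets of caps}\label{sec:cap}

For supports inside a cap we take the Gaussian source directly. The next theorem includes geodesically convex weights, for which $\kappa=n-1$. Its constant tends to Caffarelli's constant $\kappa^{-1/2}$ as $r\to0$.

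\begin{theorem}[Gaussian transport onto caps]\label{thm:cap}
Let $K\subset\Sn$ be compact and convex, with nonempty interior, and contained in a cap of radius $r<\pi/2$. Let $W$ be smooth near $K$ and satisfy \eqref{eq:CD} on $K$. If $\kappa_r=(\kappa+2)\cos^2r-2$ is positive, then $\nu\propto\mathbf 1_Ke^{-W}\sigma$ is a $\kappa_r^{-1/2}$-Lipschitz image of $\gamma_n$.
\end{theorem}

\begin{proof}
\emph{Gnomonic coordinates.}
Centre the cap at the north pole, and put $\omega=\sqrt{1+|z|^2}$ and $P(z)=(z,1)/\omega$. The set $\Omega=P^{-1}(K)$ is a convex body on which $\omega\le1/\cos r$. The pullback of $\nu$ is proportional to $\mathbf 1_\Omega e^{-U}dz$, where $U=W\circ P+N\log\omega$. For $\eta\in\R^n$, write
\[
e=DP(z)\eta,\qquad\chi=\ip z\eta/\omega^2,\qquad G=\Id+z\otimes z .
\]
Then $|e|^2=\omega^{-2}\ip{G^{-1}\eta}\eta$. The curve $s\mapsto P(z+s\eta)$ has covariant acceleration $-2\chi e$ at $s=0$. Also $(\log\omega)_\eta=\chi$ and $(\log\omega)_{\eta\eta}=|e|^2-\chi^2$. Therefore
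\begin{equation}\label{eq:U}
U_{\eta\eta}+2\chi U_\eta=\nabla^2W(e,e)+N|e|^2+N\chi^2\ge(\kappa+2)|e|^2+N\chi^2 .
\end{equation}

\emph{A qualitative bound.}
Let $S=\nabla\varphi$ be the Brenier map from $\gamma_n$ to the pullback. It is smooth, with values in the interior of $\Omega$, and $A=D^2\varphi\succ0$ \cite{Caf92,CF}. We claim that $A$ is bounded. By \cite[Corollary 3.6]{Gwo}, if $U_0$ is finite with $D^2U_0\succeq\Id$ and $U_1$ is Lipschitz, then the Brenier map from $\gamma_n$ to the normalised measure $e^{-U_0-U_1}dz$ has Lipschitz constant bounded in terms of $\Lip(U_1)$. Take $U_0=|z|^2/2+j\dist(z,\Omega)$, and let $U_1$ be a Lipschitz extension of $(U-|z|^2/2)|_\Omega$. The claim follows as $j\to\infty$, by stability of optimal maps \cite[Corollary 5.23]{Vil}.

\emph{Maximum principle.}
For $|\xi|=1$, put
\[
t=\ip{S(x)}\xi,\qquad q(x,\xi)=\frac{\varphi_{\xi\xi}(x)}{1+t^2},\qquad k=\sup q<\infty .
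\]
Let $\cL=\tr(A^{-1}D^2)-\ip{\nabla U(S)}\nabla$, $\eta=A\xi$ and $m=\tr(A^{-1}A_\xi)$. Differentiating $\log\det A=U(S)-|x|^2/2+\text{const}$ gives
\begin{equation}\label{eq:diff}
\cL t=-\ip x\xi,\qquad m=U_\eta-\ip x\xi,\qquad
\cL\varphi_{\xi\xi}=\tr\bigl((A^{-1}A_\xi)^2\bigr)+U_{\eta\eta}-1\ge\frac{m^2}n+U_{\eta\eta}-1 .
\end{equation}
Fix an interior point $z_0$ of $\Omega$. The function $\Psi=\varphi-\ip{z_0}x$ tends to $+\infty$ at infinity. Both $\nabla\Psi$ and $\cL\Psi=n-\ip{\nabla U(S)}{S-z_0}$ are bounded. For $\delta>0$, let $(x,\xi)$ maximise $q-\delta\Psi$. The value of $q$ at this pair tends to $k$ as $\delta\to0$, and there
\[
\nabla_xq=O(\delta),\qquad\cL q\le O(\delta),\qquad\eta=qG\xi ,
\]
with $G$ evaluated at $z=S(x)$. The last identity is stationarity in $\xi$. It gives
\[
\chi=qt,\qquad|e|^2=q^2(1+t^2)/\omega^2 .
\]
Apply $\cL$ to $\varphi_{\xi\xi}=q(1+t^2)$. Since $\nabla t=A\xi$, the mixed term is $4t\ip{\nabla q}\xi=O(\delta)$. Hence
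\[
\cL\varphi_{\xi\xi}\le-2\chi\ip x\xi+2q^2(1+t^2)+O(\delta).
\]
Combining this with \eqref{eq:U} and \eqref{eq:diff}, we find
\[
\Bigl(\frac{m^2}n-2\chi m+N\chi^2\Bigr)+(\kappa+2)|e|^2\le1+2q^2(1+t^2)+O(\delta).
\]
The bracket is nonnegative, so $\kappa_rq^2\le1+O(\delta)$. Thus $k\le\kappa_r^{-1/2}$.

We have shown that $0\prec A\preceq kG$ everywhere. This implies $AG^{-1}A\preceq k^2G\preceq k^2\omega^2\Id$. So $P\circ S$ is $k$-Lipschitz, and it sends $\gamma_n$ to $\nu$.
\end{proof}

\section{Compact symmetric spaces}\label{sec:sym}

For a fixed fraction of the Bakry--\'Emery range, exponential coordinates reduce the problem to the Euclidean theorem. This applies to compact semisimple groups, to Grassmannians of compact type, and to products with any number of factors.

\begin{theorem}[Symmetric spaces of compact type]\label{thm:sym}
Let $M$ be an $m$-dimensional symmetric space of compact type with $\Ric\succeq\rho g$. Let $W\in C^\infty(M)$ satisfy $\nabla^2W\succeq-\theta g$, where $0\le\theta<\rho/(3+3\pi)$. Then $\nu\propto e^{-W}\mathrm{vol}$ is a Lipschitz image of $\gamma_m$ with constant
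\[
\bigl(\rho/3-(1+\pi)\theta\bigr)^{-1/2}.
\]
\end{theorem}

\begin{proof}
Passing to a finite cover, we assume that $M=\mathsf G/\mathsf K$ is simply connected, with base point $o$. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$, orthogonal for an $\Ad$-invariant inner product that induces $g$. For $X\in\mathfrak p$, put $\Exp X=e^Xo$ and $\mathsf R_X=-(\ad X)^2|_{\mathfrak p}$. The singular values of $d\Exp_X$ are $|\sin\lambda|/\lambda$, where $\lambda^2$ runs over the eigenvalues of $\mathsf R_X$ \cite{Hel}. In particular, $\Exp$ is $1$-Lipschitz. The cut locus is the first conjugate locus \cite{Cri}. So $\Exp$ maps the convex set
\[
\mathcal D=\{X\in\mathfrak p:\|\ad X\|_{\mathrm{op}}<\pi\}
\]
diffeomorphically onto a set of full measure. By the product formula for the sine, its Jacobian $J$ satisfies
\[
-\log J(X)=\sum_{k\ge1}\frac{\zeta(2k)}{k\pi^{2k}}\tr\mathsf R_X^k\qquad(X\in\mathcal D).
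\]
Each $\tr\mathsf R_X^k$ is convex in $X$, being the $2k$-th power of a Schatten norm of $\ad X|_{\mathfrak p}$. The first term of the series is $\Ric(X,X)/6$. Hence
\begin{equation}\label{eq:jac}
D^2(-\log J)\succeq(\rho/3)\Id .
\end{equation}

Next, let $\xi\in\mathfrak p$ be the gradient of $W$ at any point, translated to $o$ by an element of $\mathsf G$. Choose a maximal abelian subspace of $\mathfrak p$ containing $\xi$. There is a restricted root $\alpha$, regarded as a vector of that subspace, with $\ip\alpha\xi=\|\ad\xi\|_{\mathrm{op}}$. The geodesic with initial velocity $Z=2\pi\alpha/|\alpha|^2$ closes at time one \cite[Chapter VII]{Hel}. The Hessian bound along the corresponding closed geodesic gives $\ip\xi Z\le\theta|Z|^2/2$. This means that $\|\ad\xi\|_{\mathrm{op}}\le\pi\theta$, so
\begin{equation}\label{eq:br}
|\ip\xi{[Y,Y']}|\le\pi\theta|Y||Y'|\qquad(Y,Y'\in\mathfrak g).
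\end{equation}

Fix $X,v\in\mathfrak p$. Put $v_t=\Ad(e^{-tX})v$ and $\mu(s)=e^{-(X+sv)}\partial_se^{X+sv}$. Then
\[
\mu(0)=\int_0^1v_t\,dt,\qquad\mu'(0)=-\int_0^1\!\!\int_0^t[v_\tau,v_t]\,d\tau\,dt .
\]
Translated to $o$, the curve $s\mapsto\Exp(X+sv)$ has velocity $\mu_{\mathfrak p}$ and covariant acceleration $\mu'_{\mathfrak p}+[\mu_{\mathfrak k},\mu_{\mathfrak p}]$. We have $|v_t|=|v|$, and at $s=0$ we have $|\mu_{\mathfrak k}||\mu_{\mathfrak p}|\le|v|^2/2$. By \eqref{eq:br}, the scalar product of this acceleration with $\nabla W$ is at least $-\pi\theta|v|^2$. Therefore
\[
D^2(W\circ\Exp)\succeq-(1+\pi)\theta\,\Id .
\]
With \eqref{eq:jac}, this shows that the pullback of $\nu$ to $\mathcal D$ satisfies $\CD(\rho/3-(1+\pi)\theta,\infty)$. Apply Caffarelli's theorem and compose with $\Exp$.
\end{proof}

\end{document}
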